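\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\newtheorem{bigcor}[bigthm]{Corollary}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{out}{Outline}

\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\pr}{par}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{Intersection theory beyond the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the bordism intersection invariant of Hatcher--Quinn and
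Klein--Williams decides whether two maps $P^p\to N^n\leftarrow Q^q$ can be
deformed to have disjoint images. In codimension at least three, it does so
precisely in the range $2p+2q+4\le 3n$. Outside that range the question is
decided by a finite stage of the Taylor tower for link maps, which we show
to converge. These results rest on a multiple disjunction theorem for link
maps, proved by general position.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about pulling two maps apart. The classical obstruction to
doing so is the bordism class of their intersection, and it is known to be
complete in the metastable range. We find the exact range in which it is
complete when both maps may move, and we give a complete criterion beyond
that range. The codimensions are assumed to be at least three.
\medskip

Let $N$ be a compact smooth manifold of dimension $n$, let $P$ and $Q$ be
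closed manifolds of dimensions $p$ and $q$, and let
$$
f\colon P\to N,\qquad g\colon Q\to N
$$
be maps. A pair of maps with disjoint images is called a {\it link map}. We
write $\cL(P\amalg Q)$ for the space of these, and we say that $f$ and $g$
{\it can be separated} if they are homotopic to a link map. In other words,
we want a dotted arrow for which
$$
\xymatrix{
& \cL(P\amalg Q)\ar[d]\\
\ast\ar[r]_(.25){(f,g)}\ar@{..>}[ur] & \map(P,N)\times\map(Q,N)
}
$$
commutes up to homotopy.

Let $E(f,g)$ be the homotopy fiber product of $f$ and $g$, and let $\xi$ be
the virtual bundle $\tau_N-\tau_P-\tau_Q$ over it. Klein and Williams
\cite{KW1}, following Hatcher and Quinn \cite{HQ}, define an obstruction
$$
\chi(f,g)\in\Omega_{p+q-n}(E(f,g);\xi)
$$
which vanishes if $f$ and $g$ can be separated. Their main theorem says that
if $g$ is an embedding, $\chi(f,g)=0$ and
\begin{equation}\label{meta}
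p+2q+3\le 2n,
\end{equation}
then $f$ can be deformed off $Q$. For a general map $g$, the invariant is by
definition that of $f\times g$ and the diagonal $\Delta\subset N\times N$
\cite[\S8]{KW1}.

The sequel \cite{KW3} goes beyond \eqref{meta} for a collection of disjoint
submanifolds, given coherent solutions for all proper subcollections. For a
single submanifold it reduces to the theorem just quoted. A better range is
known for link maps of two spheres in a sphere: Habegger and Kaiser
\cite{HK} showed that these are classified by a stable linking invariant
when $p,q\le n-3$ and $2p+2q\le 3n-5$ (see also Skopenkov \cite{Sk}). Our
first result gives a range of this kind for all manifolds and all maps.

\begin{bigthm}\label{main}
Assume $p,q\le n-3$ and
$$
2p+2q+4\le 3n.
$$
Then $f$ and $g$ can be separated if and only if $\chi(f,g)=0$.
\end{bigthm}

For $p\le n-3$ this inequality is strictly weaker than \eqref{meta}. When
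$p=q$, for instance, it allows $p$ to be about $3n/4$ rather than $2n/3$.
Neither map has to be homotopic to an embedding, and in exchange both maps
are deformed. The range cannot be enlarged.

\begin{bigthm}\label{sharp}
Assume $p,q\le n-3$ and $2p+2q+4>3n$. Then there are manifolds $P,Q,N$ of
these dimensions, with $P$ and $Q$ disconnected, and maps $f,g$ which
satisfy $\chi(f,g)=0$ but cannot be separated.
\end{bigthm}

\subsection*{Families}
Let $F_{f,g}$ be the homotopy fiber at $(f,g)$ of the vertical map in the
diagram above. When $\chi(f,g)=0$, there is a {\it generalized linking map}
$$
\mathfrak L_{f,g}\colon F_{f,g}\to\Omega^{\infty+1}E(f,g)^\xi
$$
to the loop space of the zeroth space of the Thom spectrum
\cite[\S9]{KW1}. Goodwillie and Munson \cite{GM} proved that it is
$(2n-2p-2q-3)$-connected when $(f,g)$ is a link map. This number is negative
as soon as $p+q\ge n-1$.

\begin{bigthm}\label{families}
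Assume $p,q\le n-3$ and $\chi(f,g)=0$. Then $\mathfrak L_{f,g}$ is
$$
\min(2n-p-q-3,\ 3n-2p-2q-4)\text{\rm -connected.}
$$
\end{bigthm}

\subsection*{The whole range}
By Theorem \ref{sharp}, further invariants are needed in general. To
describe them, let $X=P_1\amalg\dots\amalg P_r$ be a finite complex and let
$\cL(X)$ be the space of maps $X\to N$ under which the $P_i$ have pairwise
disjoint images. Such a map carries each finite list of points of $X$ to a
link map of a finite set, compatibly with deleting and repeating points. Let
$T_m(X)$ be the space of homotopy coherent rules of this kind, defined on
lists with at most $m$ distinct entries (see \S\ref{tower}). We obtain a
tower
$$
\cL(X)\to\dots\to T_m(X)\to\dots\to T_2(X)\to T_1(X)\simeq\map(X,N).
$$
This is a model for the Taylor tower of manifold calculus \cite{We,GW}.
Munson \cite{Mu} studied its first stages and raised the problem of finding
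connectivity estimates. As far as we know, its convergence was open.

\begin{bigthm}\label{converge}
Assume $\dim X\le d\le n-3$ and $m\ge1$. Then the map $\cL(X)\to T_m(X)$ is
$$
\bigl(3-n+(m+1)(n-d-2)\bigr)\text{\rm -connected.}
$$
In particular, $\cL(X)\simeq\holim_m T_m(X)$.
\end{bigthm}

\begin{bigcor}\label{whole}
Assume $p,q\le d\le n-3$, and choose $m\ge 1$ with $(m+1)(n-d-2)\ge n-3$.
Then $f$ and $g$ can be separated if and only if $(f,g)$ lifts up to
homotopy to $T_m(P\amalg Q)$.
\end{bigcor}

Behind these results is the following analogue for link maps of the multiple
disjunction theorem which Goodwillie and Klein \cite{GK} proved for
embeddings. The estimate is the same as theirs.

\begin{bigthm}[Multiple Disjunction]\label{disjunction}
Assume $\dim X\le n-3$. Suppose that $X$ is the union of a subcomplex $X_0$
and pairwise disjoint subcomplexes $A_1,\dots,A_k$, where $k\ge2$ and
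$\dim A_i\le a_i$. Then the $k$-cube
$$
S\mapsto\cL\Bigl(X_0\cup\bigcup_{i\in S}A_i\Bigr),\qquad
S\subset\{1,\dots,k\},
$$
is $\bigl(3-n+\sum_i(n-a_i-2)\bigr)$-cartesian.
\end{bigthm}

Here is the plan of the proof. For embeddings one starts from the fact that
restriction maps are fibrations. This is false for link maps, since the
complement of a component changes when the component crosses itself. We work
instead with a family $\phi_s$ of maps, and we replace it by
$x\mapsto\phi_{\theta(x)}(x)$, so that each point of $X$ has its own value
of the parameter.

The first step is to observe that, for a generic one-parameter family, the
relation ``the tracks of $x$ and $y$ meet'' generates an equivalence
relation whose classes have bounded size. This is where codimension three
enters. If $\theta$ is constant on the classes, then the new map has only
those intersections that were present at a single value of $s$.

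The second step is to apply this to one parameter after another, changing as
little as possible each time. If the process fails, then a limit argument
produces a finite configuration of intersections in the original family. The
third step is a dimension count, which shows that there is no such
configuration. This gives Theorem \ref{disjunction}. Theorem \ref{converge}
follows formally, and Theorems \ref{main} and \ref{families} come from
inspecting the bottom of the tower.

\subsection*{Additional remarks}
Reparametrizing the time separately at each point is an old idea. It occurs
in proofs of the Blakers--Massey theorem \cite{G2} and in sunny collapsing,
which Goodwillie used for concordance embeddings \cite{G1} and Melikhov used
to show that link concordance implies link homotopy \cite{Me}. The passage
from cubical estimates to convergence follows Goodwillie and Weiss
\cite{GW}; see also Malkiewich \cite{Ma}.

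If $Q$ is a submanifold which has to stay fixed, then one can also dispense
with \eqref{meta}, by adding higher obstructions to $\chi$. This is a formal
consequence of Goodwillie's calculus, and we record it as Theorem
\ref{fixed}.

We prove nothing in codimension two or less. If $q\ge n-2$, the inequality
of Theorem \ref{main} implies $2p<n$ and $q+2p+3\le2n$, so that the theorem
of Klein and Williams applies with $P$ and $Q$ interchanged. The one
exception is $(p,q)=(n/2,n-2)$, which we do not treat.

\begin{out}
Section 2 fixes conventions and Section 3 contains the general position
lemmas. The main geometric argument is in Section 4. Theorem
\ref{disjunction} is proved in Section 5, Theorem \ref{converge} in Section
6, Theorems \ref{main} and \ref{families} in Section 7, and Theorem
\ref{sharp} in Section 8. Section 9 is an application to higher order
linking, and Section 10 treats a fixed submanifold.
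\end{out}

\section{Language}

\subsection*{Spaces}
Mapping spaces carry the compact-open topology. A map is {\it
$\mu$-connected} if its homotopy fibers are $(\mu-1)$-connected, where
$(-1)$-connected means nonempty and lower connectivity is no condition. We
write $I=[0,1]$ and $[k]=\{1,\dots,k\}$.

Replacing $N$ by its interior does not change the homotopy type of any space
we consider. From now on, $N$ is therefore a smooth manifold without
boundary, equipped with a Riemannian metric.

\subsection*{Complexes}
A {\it complex} is a finite simplicial complex. For a point $x$ of a complex
$X$, let $\dim x$ be the dimension of the open simplex containing $x$. The
{\it weight} of a finite set $F\subset X$ is
$$
w(F)=\sum_{x\in F}(n-2-\dim x).
$$
If $\dim X\le n-3$, then every summand is at least $1$.

A decomposition $X=P_1\amalg\dots\amalg P_r$ is called a {\it coloring}. The
$P_i$ may be empty or disconnected. Maps and homotopies between colored
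complexes are required to preserve colors. Then $\cL$ is a contravariant
functor which preserves homotopy equivalences.

\subsection*{Cubes}
Our cubes $S\mapsto Y_S$, $S\subset[k]$, are contravariant. Such a cube is
{\it $\mu$-cartesian} if $Y_{[k]}\to\holim_{S\ne[k]}Y_S$ is $\mu$-connected.
A map of $k$-cubes is regarded as a $(k+1)$-cube. We use the following facts
from \cite[\S1]{G2}.
\begin{itemize}
\item[(C1)] If $Y\to Y'$ and $Y'$ are $\mu$-cartesian, then so is $Y$. If
$Y$ is $\mu$-cartesian and $Y'$ is $\infty$-cartesian, then $Y\to Y'$ is
$\mu$-cartesian.
\item[(C2)] A composite of $\mu$-cartesian maps of cubes is
$\mu$-cartesian.
\item[(C3)] If $Y_S\to Y'_S$ is $\mu$-connected for all $S\ne[k]$, then the
map of homotopy limits over these $S$ is $(\mu-k+1)$-connected.
\end{itemize}

\section{General position}

Let $\Lambda$ and $X$ be complexes, and let
$$
\phi\colon\Lambda\times X\times I^m\to N
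$$
be a map. We call a point $v$ of the domain a {\it node}, and write $x(v)$
and $s(v)=(s_1(v),\dots,s_m(v))$ for its coordinates in $X$ and $I^m$. A
{\it configuration} is a nonempty finite set $V$ of nodes with a common
$\Lambda$-coordinate. Put
$$
\pr(V)=\sum_{r=1}^m\bigl|s_r(V)-\{0\}\bigr|.
$$

\begin{defn}
The map $\phi$ is {\it generic} if every configuration $V$ satisfies
\begin{equation}\label{generic}
n\bigl(|V|-|\phi(V)|\bigr)\le\dim\Lambda+\sum_{x\in x(V)}\dim x+\pr(V).
\end{equation}
\end{defn}

\begin{lem}\label{dense}
Generic maps are dense.
\end{lem}

\begin{proof}
Embed the domain in a Euclidean space by a product of simplexwise linear
embeddings. A given map extends to an open neighborhood $O$, where it can be
approximated by a smooth map. Let $O^{(a)}$ be the manifold of $a$-tuples of
distinct points of $O$.

Sort the ordered configurations of $a$ nodes according to the following
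data: the open simplices containing their $\Lambda$- and $X$-coordinates,
which nodes have the same $X$-coordinate, and, for each $r$, which nodes
have the same $s_r$ and which have $s_r=0$ or $s_r=1$. This gives finitely
many submanifolds $C\subset O^{(a)}$. The dimension of each is at most the
right side of \eqref{generic}.

A partition of $[a]$ into $a'$ blocks determines a diagonal $D\subset N^a$
of codimension $n(a-a')$. By the multijet transversality theorem
\cite[II.4.13]{GG}, for a dense set of smooth maps $\phi\colon O\to N$ the
graphs $O^{(a)}\to O^{(a)}\times N^a$ are transverse to all of the countably
many submanifolds $C\times D$. For such a map, the image of $C$ in $N^a$
misses $D$ whenever $\dim C<n(a-a')$.
\end{proof}

Call a configuration $V$ {\it connected} if each node has the same image
under $\phi$ as some other node of $V$, and if the equivalence relation on
$V$ generated by $x(v)=x(v')$ and by $\phi(v)=\phi(v')$ has a single class.

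\begin{lem}\label{count}
Let $\phi$ be generic and $n\ge 2$. If $V$ is connected and
$\pr(V)\le|V|-a$, then
$$
w(x(V))\le\dim\Lambda+n-2-a.
$$
\end{lem}

\begin{proof}
Put $e=|V|-|\phi(V)|$. The first condition for connectedness gives
$|V|\le2e$. The second says that the bipartite multigraph with vertex set
$x(V)\amalg\phi(V)$ and edge set $V$ is connected, so $e\ge|x(V)|-1$. Using
\eqref{generic}, we get
$$
(n-2)(|x(V)|-1)\le ne-|V|\le\dim\Lambda+\sum_{x\in x(V)}\dim x-a.\qedhere
$$
\end{proof}

A {\it constraint} on $X$ is a closed symmetric subset $Z\subset X\times X$
which is disjoint from the diagonal. Given a constraint $Z$ and a map
$\psi\colon\Lambda\times X\times I\to N$, call the points $(\lambda,x)$ and
$(\lambda,x')$ of $\Lambda\times X$ {\it adjacent} if $(x,x')\in Z$ and
$$
\psi(\lambda,x,u)=\psi(\lambda,x',u')\quad\text{for some }u,u'\in I.
$$
Adjacency generates an equivalence relation on $\Lambda\times X$.

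\begin{lem}\label{classes}
Assume $\dim X\le n-3$ and $\psi$ is generic. Then each equivalence class
has at most $\dim\Lambda+n-2$ elements, and the saturation $\bar Y$ of a
closed set $Y$ is closed. If $Y'$ is a closed set disjoint from $\bar Y$,
there is a continuous function $h\colon\Lambda\times X\to I$ which is
constant on classes, equal to $1$ on $\bar Y$, and equal to $0$ on $Y'$.
\end{lem}

\begin{proof}
Take a finite set of at least two points which is connected under adjacency,
and choose a pair of nodes witnessing each adjacency in it. These nodes form
a connected configuration $V$, and $\pr(V)\le|V|$ because there is only one
parameter. By Lemma \ref{count}, $|x(V)|\le w(x(V))\le\dim\Lambda+n-2$. This
bounds the size of the classes.

The relation ``adjacent or equal'' is compact. The equivalence relation is a
composite of finitely many copies of it, so it is compact too. Hence
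saturations of closed sets are closed, and the quotient of $\Lambda\times X$
is compact Hausdorff. The images of $\bar Y$ and $Y'$ in the quotient are
disjoint and closed, and Urysohn's lemma provides $h$.
\end{proof}

\section{Synchronization}

For a constraint $Z$ on $X$, let $M(Z)\subset\map(X,N)$ be the open set of
maps which take different values at $x$ and $x'$ for every $(x,x')\in Z$.

Suppose that constraints $Z_0,Z_1,\dots,Z_k$ are given, with $k\ge1$. Say
that a finite set $F\subset X$ {\it supports} an index $i\in[k]$ if
$F\times F$ meets $Z_i-Z_0$. The constraints are {\it independent} if every
nonempty finite set $F$ supports fewer than $|F|$ indices.

\begin{thm}\label{sync}
Assume that $\dim X\le n-3$ and that the constraints are independent.
Suppose $w(F)\ge\kappa$ whenever $F$ supports all $k$ indices. Then the cube
$$
S\mapsto M\Bigl(Z_0\cup\bigcup_{i\in S}Z_i\Bigr),\qquad S\subset[k],
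$$
is $(3-n+\kappa)$-cartesian.
\end{thm}

The proof takes up the rest of this section. Put $m=k-1$ and
$Z=Z_0\cup\dots\cup Z_k$.

\subsection*{Reformulation}
Consider the subcomplexes $I_r=\{s_r=1\}$, for $r\in[m]$, and
$I_k=\bigcup_{r\in[m]}\{s_r=0\}$ of $I^m$. The intersection of the $I_i$ for
$i\in S$ is contractible if $S\ne[k]$, and empty if $S=[k]$. So the homotopy
limit of the punctured cube is the space $H$ of maps $I^m\to M(Z_0)$ which
carry $I_i$ into $M(Z_i)$ for each $i\in[k]$. The initial vertex $M(Z)$ is
equivalent to the subspace $H'=\map(I^m,M(Z))$.

Let $B=D^j$ with $j\le3-n+\kappa$. We have to deform a given map of pairs
$(B,\partial B)\to(H,H')$, through maps of pairs, into $H'$. Write its
adjoint as
$$
\phi\colon B\times X\times I^m\to N.
$$
Both $H$ and $H'$ are open in $\map(X\times I^m,N)$, so every map
sufficiently close to $\phi$ is homotopic to it as a map of pairs. By Lemma
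\ref{dense} we may assume that $\phi$ is generic. It remains fixed from now
on, and ``node'' refers to its domain.

A {\it crossing} is a pair of nodes $(v,v')$ with the same $B$-coordinate
such that $(x(v),x(v'))\in Z$ and $\phi(v)=\phi(v')$. It is an {\it
$i$-seed} if moreover $s(v)=s(v')$ and $(x(v),x(v'))\in Z_i$. The fact that
$\phi$ is a map of pairs says the following.
\begin{itemize}
\item[(S)] There are no $0$-seeds, and no seeds over $\partial B$. For
$r\in[m]$, an $r$-seed has $s_r\ne1$. A $k$-seed has $s_r\ne0$ for every
$r\in[m]$.
\end{itemize}

\subsection*{The limiting sets}
We shall push the parameter $s_r$ to $1$ at points which are tied to an
$r$-seed, and to $0$ away from such points. The sets $G_r$ defined here
contain the nodes that remain in use, in the limit, after $r$ such steps.

Two nodes {\it agree above $r$} if they have the same $B$-coordinate and the
same $s_i$ for all $i>r$. Put $\ell=j+2m+n$. For $r\in[m]$, an {\it
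$r$-chain from $v$} is a sequence of crossings
$$
(u_1,u_1'),\dots,(u_a,u_a'),\qquad 1\le a\le\ell,
$$
such that all of its nodes agree with $v$ above $r$, $x(u_1)=x(v)$,
$x(u_{i+1})=x(u_i')$ for $i<a$, and the last crossing is an $r$-seed.

Let $G_0$ be the set of all nodes. For $r\in[m]$, let $G_r$ consist of those
$v\in G_{r-1}$ such that either $s_r(v)=0$, or there is an $r$-chain from
$v$ whose nodes lie in $G_{r-1}$. Chains have bounded length, so each $G_r$
is compact.

\begin{prop}\label{noseed}
No $k$-seed has both of its nodes in $G_m$.
\end{prop}

\begin{proof}
Suppose $(v,v')$ is such a seed. Put $V_m=\{v,v'\}$. Given a finite set
$V_r\subset G_r$ with $r\ge1$, form $V_{r-1}\subset G_{r-1}$ by adjoining,
for each $u\in V_r$ with $s_r(u)\ne0$, the nodes of one $r$-chain from $u$
in $G_{r-1}$. Then $V=V_0$ is a connected configuration.

For $0\le r\le m$, let $\approx_r$ be the equivalence relation on $V$
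generated by the pairs which agree above $r$ and have either the same
$X$-coordinate or the same image under $\phi$. Let $c_r$ be its number of
classes. Each $\approx_{r-1}$ refines $\approx_r$, and $c_m=1$. We claim:
\begin{itemize}
\item[($*$)] if $u\in V$ and $s_r(u)\ne0$, then the $\approx_r$-class of $u$
contains an $r$-seed.
\end{itemize}
This is clear if $u\in V_r$, or if $u$ lies on one of the chosen $r$-chains.
Otherwise $u$ was adjoined as part of an $r'$-chain from some
$u^+\in V_{r'}$, with $r'<r$. Then $u\approx_r u^+$ and $s_r(u^+)=s_r(u)$.
Since $u^+$ was adjoined at an earlier stage than $u$, the claim follows by
induction.

For $r\in[m]$, let $\sigma_r$ be the number of $\approx_r$-classes which
contain an $r$-seed. The function $s_r$ is constant on each
$\approx_{r-1}$-class. By ($*$), it vanishes on $c_r-\sigma_r$ of the
$\approx_r$-classes, hence on at least that many $\approx_{r-1}$-classes. So
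it takes at most $c_{r-1}-c_r+\sigma_r$ nonzero values. Summing over $r$
gives
\begin{equation}\label{first}
\pr(V)\le c_0-1+\sum_{r=1}^m\sigma_r.
\end{equation}

The two nodes of a seed belong to the same $\approx_0$-class. If an
$\approx_0$-class $C$ contains an $i$-seed, then $x(C)$ supports $i$,
because there are no $0$-seeds. By independence, this happens for at most
$|C|-1$ indices $i\in[k]$. It happens for at least $\sigma_r$ classes $C$
when $i=r\le m$, and for the class of $v$ when $i=k$. Therefore
\begin{equation}\label{second}
1+\sum_{r=1}^m\sigma_r\le\sum_C(|C|-1)=|V|-c_0.
\end{equation}

Together, \eqref{first} and \eqref{second} give $\pr(V)\le|V|-2$. By Lemma
\ref{count},
$$
w(x(V))\le j+n-4<\kappa.
$$
On the other hand, (S) shows that $s_r(v)\ne0$ for all $r\in[m]$. By ($*$),
$V$ contains an $i$-seed for every $i\in[k]$. Thus $x(V)$ supports all $k$
indices, which is a contradiction.
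\end{proof}

\subsection*{The deformation}
We use compactness repeatedly in the following form.
\begin{itemize}
\item[(K)] Given finitely many continuous nonnegative functions on a compact
metric space and $\epsilon>0$, any point at which all the functions are
sufficiently small lies within $\epsilon$ of a common zero. In particular,
if there is no common zero, then there is no such point.
\end{itemize}
The space will be a space of tuples of at most $2\ell+1$ nodes, and the
functions will measure the failure of closed conditions, such as those
defining a seed or a chain, or membership in $G_r$. ``Within $\epsilon$''
always means at distance less than $\epsilon$.

For $t,h\in I$ and $\rho\in[0,2]$, define the continuous function
$$
\vartheta(t,\rho,h)=
\begin{cases}
\min\bigl(t,\max(h,1-\rho)\bigr),&\rho\le1,\\
\max\bigl(\min(t,h),(\rho-1)h\bigr),&\rho\ge1.
\end{cases}
$$
As $\rho$ increases, it goes from $t$ down to $\min(t,h)$, and then up to
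$h$. We need four properties:
\begin{itemize}
\item[(a)] $\vartheta=t$ if $\rho=0$;
\item[(b)] $\vartheta=0$ if $\rho\le1$ and $t=0$;
\item[(c)] $\vartheta=0$ if $\rho\ge1$ and $h=0$;
\item[(d)] $\vartheta=1$ if $h=1$ and either $t=1$ or $\rho=2$.
\end{itemize}

For $0\le r\le m$, put
$$
\Lambda_r=B\times I^m\times[0,2]\times I^{\{r+1,\dots,m\}},\qquad
D_r=\Lambda_r\times X.
$$
A point of $D_r$ is written $z=(b,t,\rho,s_{r+1},\dots,s_m,x)$. A {\it
collision} of a map $\psi\colon D_r\to N$ is a pair of points $z,z'$ which
have the same $\Lambda_r$-coordinate and satisfy $(x,x')\in Z$ and
$\psi(z)=\psi(z')$. It has {\it type $i$} if $(x,x')\in Z_i$.

\begin{prop}\label{deform}
For each $0\le r\le m$ and $\epsilon>0$, there are continuous maps
$\psi\colon D_r\to N$ and $\eta\colon D_r\to B\times X\times I^m$ with the
following properties.
\begin{enumerate}
\item $\eta(z)=(b,x,\theta_1(z),\dots,\theta_r(z),s_{r+1},\dots,s_m)$, where
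each $\theta_i(z)$ has the form $\vartheta(t_i,\rho,h)$ for some $h\in I$.
\item $\psi(z)$ is within $\epsilon$ of $\phi(\eta(z))$.
\item If $(z,z')$ is a collision, then $s(\eta(z))$ is within $\epsilon$ of
$s(\eta(z'))$.
\item For $i\in[r]$, there is no collision of type $i$ with $t_i=1$ or
$\rho=2$.
\item If $\rho\ge1$, then $\eta(z)$ is within $\epsilon$ of $G_r$.
\end{enumerate}
\end{prop}

\begin{proof}
For $r=0$, condition (1) defines $\eta$, and we take $\psi=\phi\circ\eta$.

Let $r\ge1$. Choose $\delta\le\epsilon$ so small that the three applications
of (K) below are valid. This choice depends only on $\epsilon$ and on data
already fixed. Take maps $\psi,\eta$ on $D_{r-1}=\Lambda_r\times X\times I$
as provided by induction for the tolerance $\delta$. For fixed $\eta$,
conditions (2), (3) and (4) are open conditions on $\psi$. Indeed, the last
two say that $\psi(z)\ne\psi(z')$ on certain compact sets of pairs. So we
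may assume that $\psi$ is generic, and apply Lemma \ref{classes} with
$\Lambda=\Lambda_r$.

Let $Y\subset D_r$ be the closed set of those $z$ for which some
$((z,u),(z',u))$ is a collision of $\psi$ of type $r$. Let $\bar Y$ be its
saturation. Let $Y'$ be the closed set of points with $\rho\ge1$ which are
not within $\delta$ of $\bar Y\cap\{\rho\ge1\}$. It is disjoint from
$\bar Y$, so Lemma \ref{classes} gives a function $h$. Define
$$
u(z)=\vartheta(t_r,\rho,h(z)),\qquad
\psi'(z)=\psi(z,u(z)),\qquad \eta'(z)=\eta(z,u(z)).
$$
We check that $\psi'$ and $\eta'$ have the required properties. Conditions
(1) and (2) are immediate.

Let $(z,z')$ be a collision of $\psi'$. Then $z$ and $z'$ are adjacent, so
$h(z)=h(z')$ and $u(z)=u(z')$. Consequently $((z,u(z)),(z',u(z)))$ is a
collision of $\psi$. This gives (3), and (4) for $i<r$. If the collision has
type $r$, then $z\in Y$ and $h(z)=1$. If also $t_r=1$ or $\rho=2$, then
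$u(z)=1$ by (d). By (2) and (3), the pair $(\eta'(z),\eta'(z'))$ would be an
$r$-seed with $s_r=1$, up to an error of $2\delta$. This is excluded by (S)
and (K). So (4) holds.

For (5), let $z$ be a point with $\rho\ge1$. By induction, $\eta'(z)$ is
within $\delta$ of $G_{r-1}$. If $h(z)=0$, then $s_r(\eta'(z))=0$ by (c),
and (K) shows that $\eta'(z)$ is within $\epsilon$ of $G_r$.

If $h(z)>0$, then $z$ is within $\delta$ of a point $z_1\in\bar Y$ with
$\rho\ge1$. Choose distinct points $z_1,\dots,z_a$, each adjacent to the
next, with $z_a\in Y$. By Lemma \ref{classes},
$a\le\dim\Lambda_r+n-2\le\ell$. The $a-1$ adjacencies, and the fact that
$z_a\in Y$, are witnessed by $a$ pairs of points of $D_{r-1}$. All of these
points have the same $\Lambda_r$-coordinate as $z_1$. Apply $\eta$ to them.
By induction, the resulting nodes are within $\delta$ of $G_{r-1}$. By (1),
(2) and (3) they form an $r$-chain from $\eta'(z)$ up to an error of
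$2\delta$; here (3) is used for the last pair, which is a collision. By (K),
$\eta'(z)$ is within $\epsilon$ of $G_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sync}]
Apply Proposition \ref{deform} with $r=m$ to obtain
$$
\psi\colon B\times I^m\times[0,2]\times X\to N.
$$
By (2) and (3), $\eta$ carries a collision of type $i$ to a pair of nodes
which is an $i$-seed up to an error of $2\epsilon$. If $\epsilon$ is small
enough, then (K) rules out the following collisions:
\begin{itemize}
\item those of type $0$, and all those over $\partial B$, by (S);
\item those of type $k$ with $\rho\le1$ and some $t_i=0$, by (b) and (S);
\item those of type $k$ with $\rho\ge1$, by (5) and Proposition
\ref{noseed}.
\end{itemize}
Together with (4), this says that $\psi$ is a homotopy of maps of pairs
$(B,\partial B)\to(H,H')$, with parameter $\rho$, and that it lands in $H'$
when $\rho=2$. By (a) and (2), its value at $\rho=0$ is within $\epsilon$ of
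$\phi$, and is therefore homotopic to $\phi$ as a map of pairs.
\end{proof}

\section{Proof of Theorem \ref{disjunction}}

Put $\mu=3-n+\sum_i(n-a_i-2)$ and $X_S=X_0\cup\bigcup_{i\in S}A_i$. By
adding each $A_i$ one color at a time and using (C2), we may assume that
each $A_i$ has a single color.

Write $A_0=X_0$, and let $K$ be the set of edges of the complete graph on
$\{0,1,\dots,k\}$. For $e=\{i,i'\}\in K$, let $Z_e$ be the constraint
consisting of the pairs of differently colored points, one in $A_i$ and the
other in $A_{i'}$. Let $Z_{00}$ consist of the pairs of differently colored
points of $X_0$. For $E\subset K$, put
$$
M_E=M\Bigl(Z_{00}\cup\bigcup_{e\in E}Z_e\Bigr).
$$
If $E(S)$ is the set of edges within $S\cup\{0\}$, then $M_{E(S)}$ is the
preimage of $\cL(X_S)$ under the fibration $\map(X,N)\to\map(X_S,N)$. The
cube $\map(X_S,N)$ is $\infty$-cartesian, since $k\ge2$. Hence the cubes
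$M_{E(S)}$ and $\cL(X_S)$ have the same initial vertex and equivalent
punctured homotopy limits. It suffices to show that the first is
$\mu$-cartesian.

Theorem \ref{sync} concerns cubes whose directions are edges, so we trade
vertices for edges one at a time. Call a triple $(R,T,E)$, with
$R\subset[k]$ and $T\subset E\subset K$, {\it admissible} if
\begin{itemize}
\item[(i)] $T$ is a forest, and the vertices of $[k]$ which it touches are
exactly those outside $R$;
\item[(ii)] whenever an edge $\{i,i'\}\in E$ with $i,i'\ne0$ lies in $T$ or
touches $R$, both $\{0,i\}$ and $\{0,i'\}$ lie in $E-T$.
\end{itemize}
Let $C(R,T,E)$ be the cube, indexed by the subsets of $R\amalg T$, whose
value at $S\amalg T'$ is $M_{E'}$. Here $E'$ consists of the edges of $E$
which do not touch $R-S$ and do not lie in $T-T'$. The cube of interest is
$C([k],\emptyset,K)$. We show that $C(R,T,E)$ is $\mu$-cartesian for every
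admissible triple, by induction on the number of edges of $E$ which touch
$R$.

Suppose there are none. If $R\ne\emptyset$, then the cube is constant in one
direction, so it is $\infty$-cartesian. If $R=\emptyset$, then it is the
cube of Theorem \ref{sync} for the constraints $Z_e$, $e\in T$, with
$Z_0=Z_{00}\cup\bigcup_{e\in E-T}Z_e$. Divide $X$ into the parts $X_0$ and
$A_i-X_0$, labeled $0,1,\dots,k$. Using (ii), we see that a pair in
$Z_e-Z_0$ has one point in each of the two parts labeled by the ends of
$e\in T$. So the edges supported by a nonempty finite set $F$ form a forest
on the set of parts which meet $F$, and there are fewer than $|F|$ of them.
Thus the constraints are independent. If $F$ supports all of $T$, then it
meets each $A_i$ by (i), and so $w(F)\ge\sum_i(n-a_i-2)$. Theorem \ref{sync}
now shows that the cube is $\mu$-cartesian.

For the inductive step, choose an edge $e\in E$ which touches $R$, taking
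one that does not contain $0$ if possible. With this choice, both
$$
(R,T,E-\{e\})\quad\text{and}\quad(R-e,T\cup\{e\},E)
$$
are admissible, and their cubes are $\mu$-cartesian by induction. Consider
the inclusion
$$
C(R,T,E)\to C(R,T,E-\{e\}).
$$
It is the identity at $S\amalg T'$ unless $S$ contains $e\cap R$. Viewed as
a cube, its face $\{S\supset e\cap R\}$ is $C(R-e,T\cup\{e\},E)$. The second
part of (C1), applied once for each element of $e\cap R$, shows that the
inclusion is $\mu$-cartesian. By the first part of (C1), so is
$C(R,T,E)$.\qed

\section{The tower}\label{tower}

Consider presheaves of spaces on the category of finite colored sets, and
write $\Map$ for the derived mapping space between two presheaves. The
restriction of $\cL$ to finite sets is one such presheaf. A colored complex
$X$ gives another,
$$
X^\bullet\colon J\mapsto X^J=\map(J,X).
$$
Composition defines a map $\cL(X)\to\Map(X^\bullet,\cL)$.

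The {\it type} of a finite colored set is its isomorphism class. Let $\cA$
be a finite collection of types which is closed under passing to subsets.
Let $X^\bullet_{\cA}\subset X^\bullet$ consist of the maps whose image has
type in $\cA$, and put
$$
T_{\cA}(X)=\Map(X^\bullet_{\cA},\cL).
$$
A homotopy of maps of colored complexes induces a homotopy of maps of these
presheaves, so $T_{\cA}$ preserves homotopy equivalences. When $\cA$
consists of the types with at most $m$ elements, we write $X^\bullet_m$ and
$T_m(X)$.

For a finite colored set $J$, the Yoneda lemma gives
$\Map(J^\bullet,\cL)\simeq\cL(J)$. The subpresheaf
$\partial J^\bullet\subset J^\bullet$ of non-surjective maps is the union,
and the homotopy colimit, of the $(J')^\bullet$ for $J'\subsetneq J$. So
restriction to $\partial J^\bullet$ is the map
$$
\cL(J)\to\holim_{J'\subsetneq J}\cL(J').
$$
Let $\mu(J)$ be its connectivity. Theorem \ref{disjunction}, with $X_0$
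empty, gives
\begin{equation}\label{points}
\mu(J)\ge3-n+|J|(n-2)\qquad\text{if }|J|\ge2.
\end{equation}

\begin{lem}\label{layers}
If $\cA\subset\cA'$, then the connectivity of $T_{\cA'}(X)\to T_{\cA}(X)$ is
at least the minimum of $\mu(J)-\dim X^J$ over the types $J$ in
$\cA'-\cA$.
\end{lem}

\begin{proof}
We may assume that $\cA'-\cA$ consists of a single type $J$. Triangulate
$X^J$ equivariantly for the automorphism group of $J$, so that the
non-injective maps form a subcomplex. The group permutes the remaining open
simplices freely. A map $J'\to X$ whose image has type $J$ is a surjection
$J'\to J$ followed by an injection, and this factorization is unique up to
an automorphism of $J$. Therefore $X^\bullet_{\cA'}$ is built from
$X^\bullet_{\cA}$ by attaching
$$
\sigma\times J^\bullet\quad\text{along}\quad
\partial\sigma\times J^\bullet\cup\sigma\times\partial J^\bullet,
$$
for one simplex $\sigma$ in each of those orbits, in order of dimension.
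These inclusions are objectwise cofibrations, so the attachments are
homotopy pushouts. Applying $\Map(-,\cL)$ to each of them gives a base
change of a $(\mu(J)-\dim\sigma)$-connected map.
\end{proof}

If $J$ has at most one point of each color, the attachments in this proof
can be made all at once, with $(X^J,\emptyset)$ in place of
$(\sigma,\partial\sigma)$. In particular, $T_1(X)\simeq\map(X,N)$.

\begin{proof}[Proof of Theorem \ref{converge}]
Put $\mu_d=3-n+(m+1)(n-d-2)$. We use induction on $d$. If $d=0$, then $X$ is
a finite set and $\cL(X)\simeq T_{m'}(X)$ for $m'\ge|X|$. The result follows
from Lemma \ref{layers} and \eqref{points}.

Let $d\ge1$. In the interior of each $d$-simplex of $X$, choose $m+1$
disjoint small $d$-simplices, numbered $1,\dots,m+1$. Let $A_i$ be the union
of those numbered $i$, and let $X_0$ be the closure of the complement of all
of them. These are subcomplexes of a subdivision. Define $X_S$ as in \S5.

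A subset of $X$ with at most $m$ points misses one of the $m+1$ sets
$A_i-X_0$. Hence $X^\bullet_m$ is the union, and the homotopy colimit, of
the $(X_S)^\bullet_m$ for $S\ne[m+1]$. So we can identify $\cL(X)\to T_m(X)$
with the composite
$$
\cL(X)\to\holim_{S\ne[m+1]}\cL(X_S)\to\holim_{S\ne[m+1]}T_m(X_S).
$$
The first map is $\mu_d$-connected by Theorem \ref{disjunction}. For
$S\ne[m+1]$, every $d$-simplex of $X$ has been punctured in $X_S$, so $X_S$
is homotopy equivalent to a complex of dimension at most $d-1$. By induction
and (C3), the connectivity of the second map is at least
$\mu_{d-1}-m=\mu_d+1$.
\end{proof}

Under the hypothesis of Corollary \ref{whole}, the map
$\cL(P\amalg Q)\to T_m(P\amalg Q)$ is surjective on path components. This
proves the corollary.

\section{Proof of Theorems \ref{main} and \ref{families}}

There are now two colors, and $X=P\amalg Q$. A type is a pair $(k,l)$ of
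cardinalities. Write $T_{1,1}$ for $T_{\cA}$, where $\cA$ consists of the
types with $k,l\le1$. By the observation after Lemma \ref{layers}, there is
a homotopy cartesian square
\begin{equation}\label{square}
\begin{gathered}
\xymatrix{
T_{1,1}(X)\ar[r]\ar[d]&\map(P\times Q,N^2-\Delta)\ar[d]\\
\map(P,N)\times\map(Q,N)\ar[r]&\map(P\times Q,N^2).
}
\end{gathered}
\end{equation}

\begin{lem}\label{low}
If $k\ge2$ and $l\le1$, then $\mu(k,l)=\mu(l,k)=\infty$. If $n\ge3$, then
$\mu(2,2)\ge3n-4$.
\end{lem}

\begin{proof}
The space $\cL(k,0)$ is $N^k$, and $\cL(k,1)$ is the $k$-fold fiber power of
the fibration $N^2-\Delta\to N$. For $k\ge2$, the $k$-cubes of partial
products and of partial fiber products are $\infty$-cartesian. This gives
the first statement.

Let $J$ have type $(2,2)$. The four pairs of differently colored points of
$J$ are the edges of a $4$-cycle $C$. For $e\in C$, let
$\Delta_e\subset N^4$ be the corresponding diagonal, and for $E\subset C$
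put
$$
W_E=N^4-\bigcup_{e\in E}\Delta_e.
$$
Thus $\cL(J)=W_C$. By the first statement and Lemma \ref{layers},
$$
\holim_{J'\subsetneq J}\cL(J')\simeq T_3(J)\simeq T_{1,1}(J).
$$
By \eqref{square}, this is the homotopy fiber product over $N^4$ of the four
spaces $W_{\{e\}}$. A proper subset $E\subset C$ is a forest. Adding one
leaf at a time, and using that $N^2-\Delta\to N$ is a fibration, we see that
$W_E$ is the homotopy fiber product of the $W_{\{e\}}$ for $e\in E$. So we
have to show that the $4$-cube $E\mapsto W_E$ is $(3n-4)$-cartesian.

For nonempty $T\subset C$, consider the face running from $W_C$ to
$W_{C-T}$. It consists of open sets and is closed under intersection. The
union of its non-terminal vertices is the complement in $W_{C-T}$ of the
submanifold $\bigcap_{e\in T}\Delta_e$, which has codimension
$n\min(|T|,3)$. So the face is $k(T)$-cocartesian, where
$k(T)=n\min(|T|,3)-1$. Since $k(T)$ is monotone in $T$, the generalized
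Blakers--Massey theorem \cite[2.5]{G2} applies. It says that the cube is
$\mu$-cartesian, where $\mu$ is the minimum of $-3+\sum_\alpha k(T_\alpha)$
over the partitions $\{T_\alpha\}$ of $C$. The partition with one block
gives $3n-4$. Every other partition gives at least $4n-7\ge3n-4$.
\end{proof}

\begin{thm}\label{bilinear}
If $p,q\le n-3$, then $\cL(P\amalg Q)\to T_{1,1}(P\amalg Q)$ is
$(3n-2p-2q-4)$-connected.
\end{thm}

\begin{proof}
By Theorem \ref{converge}, it is enough to prove this for
$T_m(X)\to T_{1,1}(X)$ with $m$ large. Apply Lemma \ref{layers}. By Lemma
\ref{low}, only the types with $k,l\ge2$ contribute, and $(2,2)$ contributes
at least $3n-4-2p-2q$. For the other types $k+l\ge5$, and \eqref{points}
gives
\begin{align*}
\mu(k,l)-kp-lq&\ge3-n+k(n-p-2)+l(n-q-2)\\
&\ge3-n+2(n-p-2)+2(n-q-2)+1\\
&=3n-2p-2q-4.\qedhere
\end{align*}
\end{proof}

Let $L_{f,g}$ be the homotopy fiber at $f\times g$ of the right vertical map
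in \eqref{square}. The two main theorems of \cite{KW1}, applied to
$f\times g$ and $\Delta\subset N^2$, say the following
\cite[\S\S8--9]{KW1}. If $\chi(f,g)=0$ and $p+q\le2n-3$, then $L_{f,g}$ is
nonempty and there is a $(2n-p-q-3)$-connected map
\begin{equation}\label{KWmap}
L_{f,g}\to\Omega^{\infty+1}E(f,g)^\xi.
\end{equation}
The inequality holds automatically when $p,q\le n-3$. By definition,
$\mathfrak L_{f,g}$ is the composite of \eqref{KWmap} with the evident map
$F_{f,g}\to L_{f,g}$.

Theorem \ref{bilinear} and \eqref{square} show that $F_{f,g}\to L_{f,g}$ is
$(3n-2p-2q-4)$-connected. This proves Theorem \ref{families}. If
$2p+2q+4\le3n$, the map is surjective on path components. Then
$\chi(f,g)=0$ implies that $F_{f,g}$ is nonempty, that is, $f$ and $g$ can
be separated. The converse holds in all dimensions, so Theorem \ref{main} is
proved.\qed

\section{Proof of Theorem \ref{sharp}}

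The examples violate a cubic relation among rational linking numbers.
Suppose $N$ is oriented and $\Q$-acyclic. Then $H^{n-1}(N^2-\Delta;\Q)$ has
a generator $\omega$ whose value on a product of two disjoint cycles is, up
to sign, their linking number. Denote a point of $\cL(2,2)$ by
$(x_1,x_2,y_1,y_2)$, and let $\omega_{ij}$ be the pullback of $\omega$ along
the projection to $(x_i,y_j)$.

\begin{lem}\label{cubic}
The product $\omega_{11}\omega_{12}\omega_{21}$ lies in the ideal of
$H^*(\cL(2,2);\Q)$ generated by $\omega_{22}$.
\end{lem}

\begin{proof}
For a finite graph $\Gamma$, let $W_\Gamma(N)$ be the space of maps from its
vertices to $N$ which take distinct values on adjacent vertices. If $e$ is
an edge, then $W_\Gamma$ is the complement in $W_{\Gamma-e}$ of the closed
codimension $n$ submanifold $W_{\Gamma/e}$. Choose an open ball
$\R^n\subset N$. Induction on the number of edges, with the Gysin sequence
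and the five lemma, shows that $W_\Gamma(\R^n)\to W_\Gamma(N)$ is a rational
homology equivalence. So we may take $N=\R^n$.

The directions of the four sides of the quadrilateral $x_1y_1x_2y_2$ define
a map $\cL(2,2)\to(S^{n-1})^4$. The sides sum to zero, so this map misses
the diagonal $S^{n-1}$. The class dual to the diagonal therefore pulls back
to zero. Its pullback is a signed sum of the four products of three distinct
$\omega_{ij}$.
\end{proof}

\begin{lem}\label{blocks}
Let $\ell$ be a prime and $2\le c\le n-3$. There is a compact simply
connected $n$-manifold $N'$, with boundary a sphere, whose reduced homology
is a finite $\ell$-group, and there are maps $\alpha\colon S^c\to N'$ and
$\beta\colon S^{n-1-c}\to N'$ with linking number $\pm1/\ell$ in $\Q/\Z$.
\end{lem}

\begin{proof}
By symmetry, assume $2c<n$. In $S^c\times S^{n-c}$, embed a $c$-sphere
$\Sigma$ representing $\ell$ times the first factor. Its normal bundle is
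stably trivial of rank greater than $c$, hence trivial. Do surgery on
$\Sigma$, and remove an open ball to get $N'$.

With coefficients in $\Z[1/\ell]$, the complement of $\Sigma$ has the
homology of $S^c$, generated by a parallel copy of $\Sigma$. Up to homotopy,
$N'$ is obtained from this complement by attaching a cell along the parallel
copy. So $N'$ is $\Z[1/\ell]$-acyclic, and it is simply connected.

Let $\alpha$ be a copy of the first factor which misses $\Sigma$, and let
$\beta$ be a meridian of $\Sigma$. The second factor meets $\Sigma$
algebraically $\ell$ times and meets $\alpha$ once. Puncturing it along
$\Sigma$ gives a chain which bounds $\pm\ell\beta$ and meets $\alpha$ once.
\end{proof}

\subsection*{The example}
Assume $p,q\le n-3$ and $2p+2q\ge3n-3$. Choose $p_1,p_2\le p$ and
$q_1,q_2\le q$ with
$$
p_1+p_2+q_1+q_2=3n-3,\qquad|p_1-p_2|\le1,\qquad|q_1-q_2|\le1.
$$
Each of these four numbers is at least $6$, and any two have sum at least
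$n+3$. Put
$$
a'=n-1-q_2,\quad a=p_1-a',\qquad b'=n-1-p_2,\quad b=q_1-b'.
$$
Then $a+b=n-1$ and $a',b'\ge2$. Moreover $a=(n-1-q_1)+b'>a'$, and similarly
$b>b'$. Define
$$
P_1=S^a\times S^{a'},\quad P_2=S^{p_2},\qquad
Q_1=S^b\times S^{b'},\quad Q_2=S^{q_2}.
$$

Apply Lemma \ref{blocks} with $(\ell,c)$ equal to $(2,a)$, $(3,a')$ and
$(5,p_2)$. This gives manifolds $N_\ell$ and maps
$\alpha_\ell,\beta_\ell$, which we take to be based. Let $N$ be the boundary
connected sum of the $N_\ell$. They are simply connected and their homology
groups have coprime orders, so
$$
N\simeq N_2\vee N_3\vee N_5\simeq N_2\times N_3\times N_5.
$$
In terms of the product, define $f$ on $P_1\amalg P_2$ and $g$ on
$Q_1\amalg Q_2$ by
\begin{align*}
f|P_1&=(\alpha_2,\alpha_3,*),&f|P_2&=(*,*,\alpha_5),\\
g|Q_1&=(\beta_2,*,\beta_5),&g|Q_2&=(*,\beta_3,*).
\end{align*}

\subsection*{The maps cannot be separated}
Suppose they are homotopic to a link map. Then $\omega_{ij}$ gives a class
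in $H^{n-1}(P_i\times Q_j;\Q)$, and the relation of Lemma \ref{cubic} holds
on $P_1\times P_2\times Q_1\times Q_2$. For degree reasons, $\omega_{22}=0$.

The group $H^{n-1}(P_1\times Q_2;\Q)$ has rank one and is detected on
$S^{a'}\times Q_2$. The value of $\omega_{12}$ on this cycle is congruent to
$\pm1/3$ modulo $\Z$, because linking numbers modulo $\Z$ depend only on
homology classes. Likewise, $\omega_{21}$ is detected on $P_2\times S^{b'}$,
where its value is congruent to $\pm1/5$. The value of $\omega_{11}$ on
$S^a\times S^b$ is congruent to $1/2$. Up to sign, the product of these
three nonzero numbers is the value of $\omega_{11}\omega_{12}\omega_{21}$ on
the fundamental class. This contradicts Lemma \ref{cubic}.

\subsection*{The invariant vanishes}
By its definition \cite[\S\S3--4]{KW1}, $\chi(f,g)$ is Poincar\'e dual to
$(f\times g)^*e$. Here $e\in h^0(N^2)$ is the stable cohomotopy Euler class
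of $N^2-\Delta\to N^2$, and $h^*$ is a twisted cohomology theory for spaces
over $N^2$. It suffices to show that $(f\times g)^*e$ vanishes after
localizing at each prime $\ell$.

For $\ell\in\{2,3,5\}$, let $N^\ell$ be the product of the two factors other
than $N_\ell$. Then $f\times g$ factors through the map
$$
(S^c\times N^\ell)\times(S^{n-1-c}\times N^\ell)\to N^2
$$
given by $\alpha_\ell$ and $\beta_\ell$. The inclusion of
$S^c\times S^{n-1-c}$ into its domain is a $\Z_{(\ell)}$-homology
equivalence of simply connected finite complexes. By the Atiyah--Hirzebruch
spectral sequence, it induces an isomorphism on $h^*(-)_{(\ell)}$. The class
$e$ vanishes on $S^c\times S^{n-1-c}$, since the two spheres can be made
disjoint by general position. For any other prime, the same argument applies
to the inclusion of a point in $N^2$. Hence $\chi(f,g)=0$.

Finally, multiply each $P_i$ and $Q_j$ by a torus so as to raise its
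dimension to $p$ or $q$, and compose $f$ and $g$ with the projections. The
Euler class remains zero, and the maps still cannot be separated.\qed

\begin{rem}
Theorem \ref{bilinear} is also sharp for families. Suppose $p+q\ge n$ and
$j=3n-2p-2q-3\ge0$. Take $N=\R^n$, so that
$T_{1,1}\simeq\map(P\times Q,S^{n-1})$. With $a=p+q+1-n$, put
$$
P_1=S^a\times S^{n-1-q},\quad P_2=S^p,\qquad
Q_1=S^a\times S^{n-1-p},\quad Q_2=S^q.
$$
As basepoint, use the link map which projects $P_1\amalg Q_2$ and
$Q_1\amalg P_2$ onto two Hopf links separated by a hyperplane. Its image in
$T_{1,1}$ is null homotopic on $P_1\times Q_1$ and on $P_2\times Q_2$. Since
$j+2a=n-1$, we can alter it on $P_1\times Q_1$ by the collapse map
$S^j\times S^a\times S^a\to S^{n-1}$. This gives an element of
$\pi_j(T_{1,1})$ with $\omega_{22}=0$ and
$\omega_{11}\omega_{12}\omega_{21}\ne0$. By Lemma \ref{cubic}, it does not
come from $\pi_j(\cL(P\amalg Q))$.
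\end{rem}

\section{Linking}

Let $P_1,\dots,P_r$ be complexes of dimensions $p_i\le n-3$, with $r\ge2$.
For $S\subset[r]$, put $X_S=\coprod_{i\in S}P_i$, and let
$\operatorname{Conf}(S,N)$ be the space of injections $S\to N$. Evaluation
defines a map of $r$-cubes
\begin{equation}\label{brunn}
\cL(X_S)\to\map\bigl(P_1\times\dots\times P_r,\operatorname{Conf}(S,N)\bigr).
\end{equation}
The total homotopy fiber of the source is the space of homotopy coherent
Brunnian link maps of \cite{KW3}.

\begin{cor}
The map \eqref{brunn} is $\mu$-cartesian, and so induces a $\mu$-connected
map of total homotopy fibers, where
$$
\mu=1-\max_ip_i+\sum_{i=1}^r(n-p_i-2).
$$
\end{cor}

\begin{proof}
Let $X=X_{[r]}$ and let $m$ be large. Let $\cA$ consist of the types with at
most $m$ elements which omit some color. Then
$T_{\cA}(X)\simeq\holim_{S\ne[r]}T_m(X_S)$. Form $\cA'$ by adjoining the
type $(1,\dots,1)$. By Theorem \ref{converge} and the observation after
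Lemma \ref{layers}, the homotopy limit of the punctured $(r+1)$-cube
\eqref{brunn} agrees with $T_{\cA'}(X)$ in a range which tends to infinity
with $m$.

So it suffices to show that $T_m(X)\to T_{\cA'}(X)$ is $\mu$-connected. A
type $(k_1,\dots,k_r)$ of size at most $m$ outside $\cA'$ has all $k_i\ge1$
and some $k_i\ge2$. By \eqref{points}, its contribution in Lemma
\ref{layers} is at least $3-n+\sum_ik_i(n-p_i-2)\ge\mu$.
\end{proof}

For comparison, Klein and Williams \cite[\S1]{KW3} conjecture the
connectivity $1+\sum_i(n-2p_i-2)$, which is at most $\mu$, for their stable
higher linking number map when $N=\R^n$.

\section{Keeping $Q$ fixed}

We end with the problem in its original form. Let $Q\subset N$ be a closed
submanifold of codimension $c=n-q\ge3$, with normal bundle $\nu$. Let
$\mathcal F_f$ be the homotopy fiber of $\map(P,N-Q)\to\map(P,N)$ at $f$. It
is nonempty exactly when $f$ can be deformed off $Q$.

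Let $E_k$ be the homotopy fiber product over $N$ of $P$ and $k$ copies of
$Q$. It carries the $\Sigma_k$-equivariant virtual bundle
$$
\xi_k=\bigoplus_{i=1}^k(\nu_i-\epsilon)-\tau_P,
$$
where $\nu_i$ is pulled back from the $i$-th copy of $Q$, $\epsilon$ is the
trivial line bundle, and $\Sigma_k$ permutes the $k$ summands. Let
$\partial_k$ be the $k$-th Goodwillie derivative of the identity functor of
based spaces.

\begin{thm}\label{fixed}
There is a tower of spaces $\mathcal F_f\to\dots\to S_2\to S_1\to S_0\simeq*$
such that $\mathcal F_f\to S_k$ is $((k+1)(c-2)+1-p)$-connected. A component
$y$ of $S_{k-1}$ lifts to $S_k$ if and only if an obstruction
$$
\chi_k(y)\in\pi_{-1}\bigl((\partial_k\wedge E_k^{\xi_k})_{h\Sigma_k}\bigr)
$$
vanishes. Thus, if $p\le(k+1)(c-2)+1$, then $f$ can be deformed off $Q$ if
and only if lifts can be chosen for which $\chi_1,\dots,\chi_k$ vanish in
turn.
\end{thm}

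For $k=1$ the group is $\Omega_{p+q-n}(E_1;\xi)$ and the inequality is
\eqref{meta}.

\begin{proof}
The space $\mathcal F_f$ is the space of sections of a fibration over $P$.
Its fiber $F_x$ at $x$ is the homotopy fiber of $N-Q\to N$ at $f(x)$, which
is $(c-2)$-connected. Let $\mathsf P_k$ be the $k$-excisive approximation to
the identity functor of unbased spaces, and let $S_k$ be the space of
sections of the fibration with fibers $\mathsf P_kF_x$. The map
$F_x\to\mathsf P_kF_x$ is $((k+1)(c-2)+1)$-connected, by \cite[2.3]{G2} and
\cite[\S1]{G3}. Passing to sections lowers the connectivity by at most $p$.

By Goodwillie's delooping theorem, in the unbased form
\cite[6.1.2.4]{Lu}, there is a natural homotopy fiber sequence
$$
\mathsf P_kF\to\mathsf P_{k-1}F\to R_kF,
$$
where $R_k$ is a functor to based spaces which is homogeneous of degree $k$.
Such a functor is determined by its restriction to based spaces
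\cite[2.1, 4.1]{G3}, and there it deloops the $k$-th layer of the identity.
Hence
$$
R_kF\simeq\Omega^\infty\Sigma
\bigl(\partial_k\wedge(\Sigma^{-1}\Sigma^\infty SF)^{\wedge k}\bigr)_{h\Sigma_k},
$$
where $SF$ is the unreduced suspension. Define $\chi_k(y)$ to be the image
of $y$ in the group of homotopy classes of sections with fibers $R_kF_x$. It
vanishes exactly when $y$ lifts.

It remains to identify this group. By the complement formula
\cite[\S5]{KW1}, $\Sigma^\infty SF_x$ is naturally the Thom spectrum of
$\nu$ over the homotopy fiber of $Q\to N$ at $f(x)$. By Poincar\'e duality
\cite[\S4]{KW1}, the spectrum of sections of a family of spectra over $P$ is
its homotopy colimit after twisting by $-\tau_P$. Homotopy colimits commute
with homotopy orbits and with smashing by $\partial_k$. So the spectrum of
sections is $\Sigma(\partial_k\wedge E_k^{\xi_k})_{h\Sigma_k}$, as required.
\end{proof}

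\end{document}
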